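\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\TA}{\mathbf{T}_{A(\mathbf{a})}}
\newcommand{\xic}{\xi_{can}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Symplectic rational homology circles and the blowdown of cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the link of a cusp singularity bounds a smooth rational homology circle, then its Milnor fillable contact structure is filled by a Liouville rational homology circle. This answers a question of Simone. The fillings are never Stein, and they yield a symplectic rational blowdown for cycles of spheres. We use them to show that the Brieskorn sphere $\Sigma(2,3,7)$, along with infinitely many other homology spheres that bound no integer homology ball, bounds a Liouville rational homology ball. We also determine which triangle singularities have symplectic rational homology ball fillings, and we compactify a Hilbert modular surface to an aspherical, non-K\"ahler symplectic 4-manifold with the rational cohomology of $S^2\times S^2$.
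\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Problem 4.5 in Kirby's list \cite{kirby} asks which rational homology 3-spheres ($\QQ S^3$s) bound rational homology 4-balls ($\QQ B^4$s). Its symplectic counterpart asks which contact $\QQ S^3$s have a $\QQ B^4$ as a strong symplectic filling. The $\QQ B^4$s behind the rational blowdown (\cite{fs97}, \cite{sym98}) and its generalizations (\cite{ssw}, \cite{bs}) are Milnor fibers. They are therefore Stein, and can be built without 3-handles.

Stein manifolds miss one of the main phenomena of the smooth problem. Fintushel--Stern \cite{fs84} showed that $\Sigma(2,3,7)$ bounds a $\QQ B^4$, although its Rohlin invariant keeps it from bounding an integer homology ball ($\ZZ B^4$). Further nontrivial elements of $\ker(\Theta^3_\ZZ\to\Theta^3_\QQ)$ were found by Akbulut--Larson \cite{al}, \c{S}avk \cite{savk}, and Simone \cite{simone}. If a $\QQ B^4$ has no 3-handles and its boundary is an integer homology sphere, then it is a $\ZZ B^4$. So none of these manifolds bounds a Stein $\QQ B^4$.

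For Brieskorn spheres, symplectic fillings were expected to do no better. A generalization of a conjecture of Gompf \cite{gompf13}, stated in \cite{cavallo}, predicts that no Brieskorn sphere has a symplectic $\QQ B^4$ filling. Alfieri--Cavallo--Matkovi\v{c} \cite{acm} proved this for every oppositely oriented Brieskorn sphere with three singular fibers. They also proved it for the Milnor fillable contact structure $\xic$ on every Brieskorn sphere outside a short list of undecided cases, which includes $\Sigma(2,3,7)$. We show that the prediction fails there.

For integers $2\le p\le q\le r$ with $1/p+1/q+1/r<1$, let $Y_{p,q,r}$ be the boundary of the plumbing whose graph has a central vertex of weight $-1$ joined to three leaves of weights $-p$, $-q$, $-r$. This is the link of a \emph{triangle singularity}, and $Y_{2,3,7}=\Sigma(2,3,7)$.

\begin{thm}\label{trianglethm}
$(\Sigma(2,3,7),\xic)$ bounds a Liouville $\QQ B^4$. More generally, $(Y_{p,q,r},\xic)$ has a strong symplectic $\QQ B^4$ filling if and only if $(p,q,r)$ is $(2,3,7)$, $(2,4,6)$, $(3,3,6)$, or $(4,4,4)$, and in these cases the filling is Liouville.
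\end{thm}

\begin{remark}
The four triples are Arnold's singularities $E_{12}$, $Z_{12}$, $Q_{12}$, and $U_{12}$. They are not rational, so they have no smoothing whose Milnor fiber is a $\QQ B^4$ (see \cite{ssw}).
\end{remark}

The same phenomenon occurs for infinitely many homology spheres. Let $4_1$ denote the figure-eight knot.

\begin{thm}\label{familythm}
For every $m\ge1$, the homology sphere $S^3_{1/m}(4_1)$ bounds a Liouville $\QQ B^4$. These manifolds are pairwise distinct. If $m$ is odd, then $S^3_{1/m}(4_1)$ is a nontrivial element of $\ker(\Theta^3_\ZZ\to\Theta^3_\QQ)$ and bounds no Stein $\QQ B^4$.
\end{thm}

Both theorems come from rational homology circles ($\QQ S^1\times B^3$s) bounded by torus bundles. We follow the notation of \cite{simone}. Call $\ba=(a_1,\ldots,a_n)$ a \emph{cusp string} if $a_i\ge2$ for all $i$ and $a_j\ge 3$ for some $j$. Set
\[T=\begin{bmatrix}1&1\\0&1\end{bmatrix},\qquad S=\begin{bmatrix}0&1\\-1&0\end{bmatrix},\qquad A(\ba)=T^{-a_1}S\cdots T^{-a_n}S.\]
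The torus bundle $\TA$ with monodromy $A(\ba)$ is the link of the cusp singularity resolved by a cycle of spheres with self-intersections $-a_1,\ldots,-a_n$. (When $n=1$, the cycle is a nodal sphere with self-intersection $2-a_1$.) Write $2^{[e]}$ for a run of $e$ twos. Let $\mathcal S$ be the set of strings that, up to cyclic reordering and reversal, have the form
\begin{equation}\label{family}
(3+e_1,2^{[e_2]},\ldots,3+e_{2k+1},2^{[e_1]},3+e_2,2^{[e_3]},\ldots,3+e_{2k},2^{[e_{2k+1}]})
\end{equation}
with $k\ge0$ and all $e_i\ge0$. The shortest ones are $(3)$, $(4,2)$, $(5,2,2)$, and $(3,3,3)$.

Simone proved that $\TA$ bounds a smooth $\QQ S^1\times B^3$ if \cite{simone} and only if \cite{simoneclass} $\ba\in\mathcal S$. He also showed that every such 4-manifold needs 3-handles, so that none is Stein. In \cite[Question 1.11]{simone} he asked whether $(\TA,\xic)$ nevertheless has a strong symplectic $\QQ S^1\times B^3$ filling. It always does.

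\begin{thm}\label{circlethm}
For a cusp string $\ba$, the following are equivalent.
\begin{enumerate}[(a)]
\item $\TA$ bounds a smooth $\QQ S^1\times B^3$.
\item $\ba\in\mathcal S$.
\item $(\TA,\xic)$ bounds a Liouville $\QQ S^1\times B^3$.
\end{enumerate}
\end{thm}

The filling is explicit. We will see that if $\ba\in\mathcal S$, then $A(\ba)$ is the square of an integer matrix of determinant $-1$.

\begin{definition}\label{Vdef}
Let $B\in GL(2,\ZZ)$ satisfy $\det B=-1$ and $\tr B\ne0$. Choose linear coordinates $x=(x_1,x_2)$ on $\RR^2$ in which $B=\mathrm{diag}(\beta,-\beta^{-1})$ with $\beta>0$, and let $y=(y_1,y_2)$ be the dual coordinates. On $T^2\times\RR^2$, where $T^2=\RR^2/\ZZ^2$, set
\[\lambda=y_1\,dx_1+y_2\,dx_2,\qquad \Phi(x,y_1,y_2)=(Bx,\ \beta^{-1}y_1,\ -\beta y_2).\]
Define
\[\widehat V_B=\{y_1>0\}/\Phi,\qquad V_B=\{y_1>0,\ |y_1y_2|\le1\}/\Phi,\qquad N_B=\{y_1>0,\ y_2=0\}/\Phi.\]
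\end{definition}

\begin{remark}\label{credit}
The ingredients of $V_B$ are classical. Its double cover is the Liouville domain with disconnected boundary of Mitsumatsu \cite{mitsumatsu} and Geiges \cite{geiges}; see also Huang's mapping tori \cite{huang}. Smoothly, $V_B$ is a twisted interval bundle, like the rational homology circles of Kawauchi \cite{kawauchi} and Simone. Its interior is diffeomorphic to the complement of the cycle of curves in a half Inoue surface \cite{inoue}. The new observation is that, on exactly the torus bundles of Simone's classification, a free orientation-reversing involution extends to a symmetry of the Mitsumatsu--Geiges Liouville form. For other strong fillings of cusp links, see Kasuya--Oba \cite{ko}.
\end{remark}

\subsection{Symplectic cut-and-paste}
Simone's question was motivated by the prospect of a symplectic surgery along cycles of spheres. To \emph{blow up} a string is to replace cyclically adjacent entries $(a,a')$ by $(a+1,1,a'+1)$, or to replace a string $(a)$ by $(a+2,1)$. This records the effect of blowing up a node of the cycle. A string is \emph{admissible} if it is obtained from a string in $\mathcal S$ by zero or more blowups.

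\begin{thm}\label{blowdownthm}
Let $(X,\omega)$ be a compact connected symplectic 4-manifold, possibly with boundary. Let $D=D_1\cup\cdots\cup D_n$, $n\ge2$, be a cycle of embedded symplectic spheres in its interior that meet transversely and positively. Suppose that $D_i^2=-a_i$ and that $(a_1,\ldots,a_n)$ is admissible. Then, after a small isotopy of $D$, there are a regular neighborhood $\nu D$ and a matrix $B$ such that
\[X_D=(X\setminus\nu D)\cup V_B\]
has a symplectic form that agrees with $\omega$ on $X\setminus\nu D$. Moreover,
\[b_1(X_D)=b_1(X),\qquad\chi(X_D)=\chi(X)-n,\qquad\sigma(X_D)=\sigma(X)+n.\]
\end{thm}

A symplectic sphere with one positive node and self-intersection $-1$ corresponds to the string $(3)$. It can be blown down by first blowing up its node.

Exoticness of the result needs no Seiberg--Witten computation. Let $Z$ be the quotient of $S^2\times S^2$ by the product of the antipodal map and a reflection. This is a rational homology 4-sphere with fundamental group $\ZZ_2$.

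\begin{cor}\label{exoticcor}
In Theorem \ref{blowdownthm}, suppose that $X$ is closed, that $X\setminus D$ is simply connected, and that the intersection form of $X_D$ is odd. Then $X_D$ is homeomorphic but not diffeomorphic to $b_2^+(X)\,\CP^2\,\#\,(b_2^-(X)-n)\,\overline{\CP}{}^2\,\#\,Z$.
\end{cor}

The fillings $V_B$ also close up the ends of Hilbert modular surfaces. The resulting manifolds can be very small.

\begin{thm}\label{hilbertthm}
There is a closed aspherical symplectic 4-manifold that has the rational cohomology ring of $S^2\times S^2$ and is not homotopy equivalent to a K\"ahler surface. It contains a Hilbert modular surface $\HH^2/\Gamma$ as a dense open set, and its symplectic form extends the invariant K\"ahler form.
\end{thm}

We have not found an application of Corollary \ref{exoticcor} that improves on the smallest known exotic 4-manifolds. A positive answer to the following question would give a simply connected symplectic 4-manifold with $b_2^+=b_2^-=3$, namely the double cover of $X_D$.

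\begin{question}
Is there a pair $(X,D)$ as in Theorem \ref{blowdownthm} with $X$ closed, $X\setminus D$ simply connected, $b_2^+(X)=1$, and $b_2^-(X)=n+1$?
\end{question}

\subsection{Organization}
In Section \ref{balls}, we deduce Theorems \ref{trianglethm} and \ref{familythm} from Theorem \ref{blowdownthm} and the basic properties of $V_B$. Those properties are established in Section \ref{circles}, which also contains the proof of Theorem \ref{circlethm}. In Section \ref{blowdown}, we prove Theorem \ref{blowdownthm}, Corollary \ref{exoticcor}, and Theorem \ref{hilbertthm}. Sections \ref{circles} and \ref{blowdown} do not depend on Section \ref{balls}.

\section{Rational homology spheres bounding Liouville rational homology balls}\label{balls}

We begin with a standard observation.

\begin{lem}\label{exactlem}
A strong symplectic filling $(W,\omega)$ that is a $\QQ B^4$ is a Liouville domain.
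\end{lem}

\begin{proof}
Extend the Liouville form given near $\partial W$ to a 1-form $\lambda_0$ on $W$. Then $\omega-d\lambda_0$ is closed and supported in the interior. Since $H^2(W,\partial W;\RR)=0$, it equals $d\eta$ for some $\eta$ supported in the interior. The form $\lambda_0+\eta$ is the required primitive of $\omega$.
\end{proof}

\noindent\textbf{Theorem \ref{trianglethm}.} \textit{$(Y_{p,q,r},\xic)$ has a strong symplectic $\QQ B^4$ filling if and only if $(p,q,r)$ is $(2,3,7)$, $(2,4,6)$, $(3,3,6)$, or $(4,4,4)$, and in these cases the filling is Liouville.}

\begin{proof}
Recall that any resolution of a normal surface singularity, cut off along the link, has a K\"ahler form that makes it a strong filling of $\xic$. Let $X_0$ be the resolution given by the plumbing graph. Denote its central curve by $C_0$ and its other curves by $C_p,C_q,C_r$.

Suppose first that there is a strong $\QQ B^4$ filling. For a strong filling of a contact $\QQ S^3$, the number $c_1^2-2\chi-3\sigma$ depends only on the contact structure \cite[Theorem 4.5]{gompf98}. For a $\QQ B^4$ it equals $-2$. By adjunction, the canonical class of $X_0$ is $-(2C_0+C_p+C_q+C_r)$, whose square is $8-(p+q+r)$. Since $\chi(X_0)=5$ and $\sigma(X_0)=-4$, we obtain $p+q+r=12$. This leaves the triples
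\[(2,3,7),\quad(2,4,6),\quad(2,5,5),\quad(3,3,6),\quad(3,4,5),\quad(4,4,4).\]
The corresponding values of $|H_1(Y_{p,q,r})|=pqr-pq-qr-rp$ are $1,4,5,9,13,16$. This order must be a square \cite[Lemma 3]{cg}, which excludes $(2,5,5)$ and $(3,4,5)$.

Now let $(p,q,r)$ be one of the four remaining triples, and let $X$ be the resolution obtained from $X_0$ by contracting $C_0$. Then $b_1(X)=0$ and $\chi(X)=4$. The exceptional set of $X$ consists of three smooth rational curves with self-intersections $1-p$, $1-q$, $1-r$. They pass through a common point with distinct tangent lines and are otherwise disjoint.

Push one of the curves off this point by a $C^1$-small isotopy. It remains symplectic, and its intersections with the other two remain transverse and positive. We obtain a cycle $D$ of three symplectic spheres with string $(p-1,q-1,r-1)$. The strings $(2,2,5)$ and $(3,3,3)$ lie in $\mathcal S$. The other two are admissible because of the blowups
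\[(3)\to(5,1)\to(6,1,2)\qquad\text{and}\qquad(4,2)\to(5,1,3).\]

By Theorem \ref{blowdownthm}, $W=X_D$ is a strong filling of $(Y_{p,q,r},\xic)$ with $b_1(W)=0$ and $\chi(W)=4-3=1$. Since $\partial W$ is connected, $b_3(W)=b_1(W,\partial W)=0$. Hence $b_2(W)=0$, and $W$ is a $\QQ B^4$. It is Liouville by Lemma \ref{exactlem}.
\end{proof}

For the next theorem we attach a single 2-handle to a rational homology circle, as in \cite{al} and \cite[Lemma 1.1]{simone}. The handle is now a Weinstein handle.\\

\noindent\textbf{Theorem \ref{familythm}.} \textit{For every $m\ge1$, the homology sphere $S^3_{1/m}(4_1)$ bounds a Liouville $\QQ B^4$. These manifolds are pairwise distinct. If $m$ is odd, then $S^3_{1/m}(4_1)$ is a nontrivial element of $\ker(\Theta^3_\ZZ\to\Theta^3_\QQ)$ and bounds no Stein $\QQ B^4$.}

\begin{proof}
Let $B=\left[\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right]$. By Lemma \ref{Vlem}, $V_B$ is a Liouville $\QQ S^1\times B^3$ with contact boundary
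\[M=(T^2\times\RR)/(x,s)\sim(B^2x,\,s-2\log\beta),\qquad\xi=\ker(e^s\,dx_1+e^{-s}\,dx_2).\]
The curve $\gamma=\{x=0\}$ is Legendrian. Its complement is the punctured torus bundle with monodromy $B^2=\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$, which is the complement of $4_1$. Thus $M=S^3_0(4_1)$, and $\gamma$ is the core of the surgery solid torus. The framings of $\gamma$ are the slopes $\mu+j\ell$, $j\in\ZZ$, where $\mu$ and $\ell$ are the meridian and longitude of $4_1$.

We claim that the contact framing of $\gamma$ is $\mu$. This framing is given by the vector field $e^{-s}\partial_{x_1}-e^s\partial_{x_2}$, and is homotopic to the framing $e^{-s}\partial_{x_1}$. The latter is preserved, up to scale, by the orientation-reversing diffeomorphism $h(x,s)=(Bx,s)$ of $(M,\gamma)$. Now $h$ preserves the slope $\ell$, and it preserves the slope $\mu$ by \cite{gl}. So it takes the slope $\mu+j\ell$ to the slope $\mu-j\ell$. The only framing that it preserves is therefore $\mu$, which proves the claim.

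Stabilize $\gamma$ a total of $m-1$ times, and attach a Weinstein 2-handle \cite{weinstein} to $V_B$ along the result. This gives a Liouville domain. It is a $\QQ B^4$ because $\gamma$ generates $H_1(V_B;\QQ)$. By the claim, its boundary is given by the $0$-framed knot $4_1$ together with a $(-m)$-framed meridian. A slam-dunk identifies this with $S^3_{1/m}(4_1)$.

The Casson invariant of $S^3_{1/m}(4_1)$ is $-m$, so these manifolds are distinct. For odd $m$ the Rohlin invariant is nonzero, so $S^3_{1/m}(4_1)$ bounds no $\ZZ B^4$. Finally, if $W$ is a Stein $\QQ B^4$, then $H_1(W,\partial W)\cong H^3(W)=0$ and $H_2(W)$ is free. When $H_1(\partial W)=0$, this forces $W$ to be a $\ZZ B^4$.
\end{proof}

\section{Torus bundles bounding Liouville rational homology circles}\label{circles}

We first check that Definition \ref{Vdef} produces what it should.

\begin{lem}\label{Vlem}
$(V_B,\lambda)$ is a Liouville domain, and it is a twisted interval bundle over $N_B$, the mapping torus of $B$. Its boundary is the torus bundle
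\[(T^2\times\RR)/(x,s)\sim(B^2x,\,s-2\log\beta)\]
with the contact form $e^s\,dx_1+e^{-s}\,dx_2$. Moreover,
\[H_1(V_B)\cong\ZZ\oplus\ZZ^2/(B-I)\ZZ^2,\qquad H_2(V_B)\cong\ZZ_2,\qquad H_3(V_B)=0.\]
In particular, $V_B$ is a $\QQ S^1\times B^3$, and $H_1(\partial V_B;\QQ)\to H_1(V_B;\QQ)$ is an isomorphism.
\end{lem}

\begin{proof}
Since $\tr B\neq0$, we have $\beta\ne1$. In the coordinates $s=\log y_1$ and $u=y_1y_2$ on $\{y_1>0\}$, the map $\Phi$ is
\[(x,s,u)\mapsto(Bx,\ s-\log\beta,\ -u).\]
So $\Phi$ acts freely and properly, and $V_B=\{|u|\le1\}/\Phi$ is a twisted interval bundle over $N_B=\{u=0\}/\Phi$. We compute
\[\Phi^*\lambda=(\beta^{-1}y_1)(\beta\,dx_1)+(-\beta y_2)(-\beta^{-1}dx_2)=\lambda,\]
so $\lambda$ descends to $\widehat V_B$. The form $d\lambda$ is symplectic, with Liouville field $y_1\partial_{y_1}+y_2\partial_{y_2}$. The derivative of $u$ along this field is $2u$, so the field points transversely out of $V_B$. Since $\Phi$ exchanges $\{u=1\}$ and $\{u=-1\}$, we have $\partial V_B=\{u=1\}/\Phi^2$. On this hypersurface, $\lambda=e^sdx_1+e^{-s}dx_2$.

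The matrix $B$ acts on $H_2(T^2)$ by $-1$, and $\det(B-I)=-\tr B\ne0$. The Wang sequence of $N_B$ now gives the stated homology groups. The boundary $\partial V_B$ also has $b_1=1$, since $B^2-I=(\tr B)B$ is nonsingular, and it doubly covers $N_B$. The last assertion follows.
\end{proof}

\begin{remark}
The hypersurface $N_B$ is one-sided, so some loop meets it exactly once. It therefore represents a nonzero class in $H_3(W;\ZZ_2)$ for every 4-manifold $W$ containing $V_B$. In particular, every filling constructed in this paper needs 3-handles.
\end{remark}

Next we relate strings to matrices. Let $\ba=(a_1,\ldots,a_n)$ be obtained from a cusp string by zero or more blowups, and extend it periodically to all $i\in\ZZ$. Starting from a basis $v_0,v_1$ of $\ZZ^2$ with $\det(v_0,v_1)=1$, define vectors $v_i$ by
\begin{equation}\label{recursion}
v_{i-1}+v_{i+1}=a_iv_i.
\end{equation}
Then $\det(v_i,v_{i+1})=1$ for all $i$, and there is a unique $A\in SL(2,\ZZ)$ with $Av_i=v_{i+n}$ for all $i$. Since $(v_{i+1},v_i)=(v_i,v_{i-1})\,T^{-a_i}S$, the matrix of $A$ in the basis $(v_1,v_0)$ is $A(\ba)$. Blowing up the string inserts the vector $v_i+v_{i+1}$ between $v_i$ and $v_{i+1}$, once in each period, and does not change $A$.

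\begin{lem}\label{fanlem}
With this notation:
\begin{enumerate}[(a)]
\item $\tr A>2$, and if $\ba$ is admissible, then $A=B^2$ for some $B\in GL(2,\ZZ)$ with $\det B=-1$ and $\tr B\neq0$;
\item $\det(v_i,v_j)>0$ whenever $i<j$, and all the $v_i$ lie in one of the four open quadrants cut out by the eigenlines of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Both statements are preserved by blowups, so we may assume that $\ba$ is a cusp string. Set
\[G=\begin{bmatrix}1&1\\0&-1\end{bmatrix},\qquad J=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad L=JTJ=\begin{bmatrix}1&0\\1&1\end{bmatrix}.\]
Direct multiplication gives $G^{-1}(T^{-a}S)G=T^{a-2}L$. Thus $A$ is conjugate in $GL(2,\ZZ)$ to a positive word in $T$ and $L$ that involves both letters, and so $\tr A>2$.

Suppose that $\ba$ has the form \eqref{family}. A block $(3+e,2^{[e']})$ contributes $T^{e+1}L^{e'+1}$ to the word. Setting $w=T^{e_1+1}L^{e_2+1}\cdots T^{e_{2k+1}+1}$, we see that the whole word is
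\[w\cdot L^{e_1+1}T^{e_2+1}\cdots L^{e_{2k+1}+1}=w\cdot JwJ=(wJ)^2.\]
The matrix $wJ$ has determinant $-1$. Cyclically reordering or reversing $\ba$ replaces $A$ by a conjugate of $A^{\pm1}$, which is again such a square. Finally, $\tr B\ne0$ because $\tr A=(\tr B)^2+2$. This proves (a).

For fixed $i$, the numbers $d_j=\det(v_i,v_j)$ satisfy $d_i=0$, $d_{i+1}=1$, and $d_{j+1}-d_j=(d_j-d_{j-1})+(a_j-2)d_j$. By induction they increase for $j\ge i$, so $d_j>0$ for $j>i$. The eigenvalues of $A$ are positive and irrational. Hence $v_0$ lies in an open quadrant, and this quadrant contains every $v_{kn}=A^kv_0$. If $kn<j<(k+1)n$, the determinant inequalities show that $v_j$ is a positive combination of $v_{kn}$ and $v_{(k+1)n}$. This proves (b).
\end{proof}

From now on, if $\ba$ is admissible, we fix $B$ as in Lemma \ref{fanlem}. We choose the signs of the coordinates in Definition \ref{Vdef} so that every $v_i$ lies in $\{x_1>0,\ x_2>0\}$.\\

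\noindent\textbf{Theorem \ref{circlethm}.} \textit{For a cusp string $\ba$, the following are equivalent: (a) $\TA$ bounds a smooth $\QQ S^1\times B^3$; (b) $\ba\in\mathcal S$; (c) $(\TA,\xic)$ bounds a Liouville $\QQ S^1\times B^3$.}

\begin{proof}
The implication (a)$\Rightarrow$(b) is \cite[Theorem 1.1]{simoneclass}, and (c)$\Rightarrow$(a) is immediate. Assume (b).

Write points of $\HH^2=\HH\times\HH$ as $(x_1+it_1,\,x_2+it_2)$. Let $\ZZ^2$ act by translations in $x$, and let $A$ act linearly on both $x$ and $t$. By \cite[\S2]{hirzebruch}, the cusp singularity with string $\ba$ is obtained by adding a point to $\HH^2/(\ZZ^2\rtimes\langle A\rangle)$ at the end $t_1t_2\to\infty$. By Kasuya \cite{kasuya}, $(\TA,\xic)$ is contactomorphic to the image of the hypersurface $\{t_1t_2=1\}$ with its field of complex tangencies
\[\ker\Big(\frac{dx_1}{t_1}+\frac{dx_2}{t_2}\Big).\]
(This identification also follows from \cite{lo} and the classification in \cite{honda}.) The substitution $y_j=1/t_j$ turns the action of $A=B^2$ into $\Phi^2$. It turns this contact manifold into $(\partial V_B,\ker\lambda)$. By Lemma \ref{Vlem}, $V_B$ is the required filling.
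\end{proof}

\section{Blowing down cycles of symplectic spheres}\label{blowdown}

Our proof of Theorem \ref{blowdownthm} is toric, in the spirit of Symington's treatment of the rational blowdown \cite{sym98}. We model a neighborhood of the cycle on a periodic polygon in the quadrant $Q=\{y_1>0,\ y_2>0\}$. We then continue the model past the edges of the polygon to the axis $y_2=0$, where $\Phi$ folds it up.

Fix an admissible string $\ba$ of length $n\geq2$ and positive numbers $\ell_1,\ldots,\ell_n$, extended periodically. The intersection matrix of a cycle with string $\ba$ is negative definite, as this holds for cusp strings and is preserved by blowups. Its off-diagonal entries are nonnegative, so the inverse of its negative has nonnegative entries and positive diagonal. Hence there are $n$-periodic numbers $z_i>0$ with
\begin{equation}\label{areas}
a_iz_i-z_{i-1}-z_{i+1}=\ell_i.
\end{equation}
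Set
\[\Delta=\{y\in\RR^2:\langle y,v_i\rangle\ge z_i\text{ for all }i\in\ZZ\}.\]
This set is invariant under $A^*(y_1,y_2)=(\beta^{-2}y_1,\beta^2y_2)$, which is the action of $\Phi^2$ on the $y$-plane. Let $P_i$ be the point with $\langle P_i,v_i\rangle=z_i$ and $\langle P_i,v_{i+1}\rangle=z_{i+1}$. Let $\Pi$ be the union of the segments $[P_{i-1},P_i]$.

\begin{lem}\label{polygonlem}
The broken line $\Pi$ lies in $Q$ and meets each ray of $Q$ from the origin exactly once. Moreover, $\Delta=\bigcup_{\tau\ge1}\tau\Pi$. The edge $[P_{i-1},P_i]$ of $\Delta$ has primitive inward normal $v_i$ and lattice length $\ell_i$.
\end{lem}

\begin{proof}
Fix $j$, and set $u_i=\langle P_j,v_i\rangle-z_i$. Then $u_j=u_{j+1}=0$. By \eqref{recursion} and \eqref{areas}, we have $u_{i-1}+u_{i+1}-a_iu_i=\ell_i$. The solution of this recursion is
\[u_m=\sum_{j<i<m}\ell_i\det(v_i,v_m)\quad(m>j+1),\qquad u_m=\sum_{m<i\le j}\ell_i\det(v_m,v_i)\quad(m<j).\]
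These numbers are positive by Lemma \ref{fanlem}(b). Thus $P_j\in\Delta$, and so $\Pi\subset\Delta$. The vector $P_{i-1}-P_i$ pairs to $0$ with $v_i$ and to $\ell_i$ with $v_{i+1}$. This gives the assertions about the edges.

Write $v_0=(c_1,c_2)$, where $c_1,c_2>0$. If $y\in\Delta$, then
\[\langle y,v_{kn}\rangle=\beta^{2k}c_1y_1+\beta^{-2k}c_2y_2\ge z_0>0\quad\text{for all }k\in\ZZ.\]
Letting $k\to\pm\infty$ shows that $y_1,y_2>0$. So $\Delta\subset Q$.

Since $\Pi$ is connected and $A^*$-invariant, $y_2/y_1$ takes every positive value on it. Hence $\Pi$ meets every ray of $Q$. Let $y\in\Pi$. Then one of the inequalities defining $\Delta$ is an equality at $y$. Because every $z_i$ is positive, $\tau y\notin\Delta$ for $0<\tau<1$, while all the inequalities are strict at $\tau y$ for $\tau>1$. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowdownthm}]
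By \cite[Lemma 2.3]{gompf95}, a small isotopy through symplectic surfaces makes the intersections of the spheres $D_i$ $\omega$-orthogonal. Let $\ell_i$ be the area of $D_i$, and form $\Delta$ and $\Pi$ as above.

Consecutive normals $v_i,v_{i+1}$ form a basis of $\ZZ^2$, so $\Delta$ is the moment polygon of a noncompact toric symplectic 4-manifold (see \cite{sym03}). This manifold is obtained from $(T^2\times\Delta,d\lambda)$ by collapsing the circles in the direction $v_i$ over the $i$th edge. The map $\Phi^2$ induces a symplectomorphism of it. This symplectomorphism generates a free and proper action, because $A^*$ does so on $\Delta$. Let $M$ be the quotient.

The edges of $\Delta$ give a cycle $D'\subset M$ of $n$ symplectic spheres that meet orthogonally. By \eqref{recursion} and Lemma \ref{polygonlem}, the $i$th sphere has self-intersection $-a_i$ and area $\ell_i$. An orthogonal configuration of symplectic surfaces has a neighborhood determined up to symplectomorphism by its graph, genera, self-intersections, and areas (\cite[Proposition 3.5]{sym98}; see also \cite{gs}). Let $U\subset M$ be the part lying over $\bigcup_{1\le\tau<1+\varepsilon}\tau\Pi$. For small $\varepsilon$, we may thus identify $(U,D')$ symplectically with a neighborhood of $D$ in $X$.

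The map $\Phi$ exchanges $\{y_1>0,y_2>0\}$ and $\{y_1>0,y_2<0\}$, so
\[\widehat V_B\setminus N_B=(T^2\times Q)/\Phi^2.\]
In particular, $U\setminus D'$ is also an open subset of $\widehat V_B$, with the same symplectic form $d\lambda$.

Smooth the corners of $(1+\varepsilon/2)\Pi$, $A^*$-invariantly, to obtain a curve $\Pi'$ that lies between $\Pi$ and $(1+\varepsilon)\Pi$ and meets each ray of $Q$ once, transversely. Let $H=(T^2\times\Pi')/\Phi^2$, a hypersurface in $U\setminus D'$. In $X$, it bounds a regular neighborhood $\nu D$. In $\widehat V_B$, it bounds a compact domain $V'$ containing $N_B$. The Liouville flow carries $H$ to $\partial V_B$, so $V'$ is diffeomorphic to $V_B$. Both $\nu D$ and $V'$ lie on the side of $H$ that faces the origin of the $y$-plane, and their symplectic forms agree near $H$. Hence $X_D=(X\setminus\nu D)\cup_H V'$ is symplectic, with the form $\omega$ on $X\setminus\nu D$.

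We have $\chi(\nu D)=n$, $\sigma(\nu D)=-n$, and $\chi(V_B)=\sigma(V_B)=0$. This gives the formulas for $\chi$ and $\sigma$. The map $H_2(X;\QQ)\to H_2(X,X\setminus D;\QQ)\cong\QQ^n$ is onto, because the intersection matrix of $D$ is nonsingular. Also $H_1(X,X\setminus D)\cong H^3(D)=0$. Therefore $b_1(X\setminus D)=b_1(X)$. By the last assertion of Lemma \ref{Vlem} and the Mayer--Vietoris sequence, $b_1(X_D)=b_1(X\setminus D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exoticcor}]
The image of $\pi_1(\partial V_B)$ in $\pi_1(V_B)$ has index two. So $\pi_1(X_D)\cong\ZZ_2$ by van Kampen's theorem. By Theorem \ref{blowdownthm}, $b_2^+(X_D)=b_2^+(X)\ge1$ and $b_2^-(X_D)=b_2^-(X)-n$. The intersection form of $X_D$ is odd. It is therefore diagonal, by the classification of indefinite forms or by Donaldson's theorem.

A closed oriented smooth 4-manifold with fundamental group $\ZZ_2$ and odd intersection form is determined up to homeomorphism by that form \cite[Theorem C]{hk}. This gives the homeomorphism. The double cover of $X_D$ is symplectic and has $b_2^+\geq3$, so it has a nonzero Seiberg--Witten invariant \cite{taubes}. The double cover of the standard manifold is a connected sum of two manifolds with $b_2^+>0$, so its invariants vanish.
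\end{proof}

\begin{example}
Take a rational elliptic surface with twelve nodal fibers, and blow up a smooth point on each of $k\le12$ of them. The proper transforms are disjoint nodal spheres of self-intersection $-1$. Their complement is simply connected, since the exceptional spheres kill their meridians. Blowing all of them down gives a closed symplectic 4-manifold with $b_2^+=1$ and $b_2^-=9$ whose fundamental group is the free product of $k$ copies of $\ZZ_2$.
\end{example}

For the last theorem no resolution is needed. The invariant K\"ahler form on a cusp of a Hilbert modular surface is already the form $d\lambda$. We use \cite[\S\S1--2]{hirzebruch} for the standard facts about these surfaces.\\

\noindent\textbf{Theorem \ref{hilbertthm}.} \textit{There is a closed aspherical symplectic 4-manifold that has the rational cohomology ring of $S^2\times S^2$ and is not homotopy equivalent to a K\"ahler surface. It contains a Hilbert modular surface $\HH^2/\Gamma$ as a dense open set, and its symplectic form extends the invariant K\"ahler form.}

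\begin{proof}
Let $F=\QQ(\sqrt5)$, with ring of integers $\mathcal O=\ZZ[\beta]$, where $\beta=(1+\sqrt5)/2$ is the fundamental unit. The element $\varpi=8+\sqrt5$ is totally positive and has norm $59$. Let $\Gamma\subset PSL(2,\mathcal O)$ be the subgroup of matrices that are upper triangular modulo $\varpi$. It has index $60$.

We claim that $\Gamma$ is torsion-free. A nontrivial torsion element of $PSL(2,\mathcal O)$ lifts to a matrix whose eigenvalues are primitive $m$th roots of unity, where $m\ge3$ and $\varphi(m)\le4$. If this matrix were triangular modulo $\varpi$, then $\mathbb F_{59}^\times$ would have an element of order $m$. This is impossible, since $58=2\cdot29$. Thus $X^0=\HH^2/\Gamma$ is an aspherical manifold. By Siegel's formula,
\[\chi(X^0)=60\cdot2\zeta_F(-1)=60\cdot\tfrac{2}{30}=4.\]
By \cite{serre}, $\Gamma$ has finite abelianization, so $b_1(X^0)=0$.

The group $\Gamma$ has two cusps, $\infty$ and $0$. They are exchanged by the holomorphic isometry $z\mapsto-1/(\varpi z)$, which normalizes $\Gamma$. The stabilizer of $\infty$ consists of the maps $z\mapsto\beta^{2k}z+b$ with $k\in\ZZ$ and $b\in\mathcal O$. Identify $\mathcal O$ with a lattice in $\RR^2$ using the two real embeddings of $F$. Multiplication by $\beta$ is then the automorphism $B=\mathrm{diag}(\beta,-\beta^{-1})$ of this lattice. Writing $z_j=x_j+it_j$ and $y_j=1/t_j$, the invariant K\"ahler form becomes
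\[\frac{dx_1\wedge dt_1}{t_1^2}+\frac{dx_2\wedge dt_2}{t_2^2}=d(y_1\,dx_1+y_2\,dx_2)=d\lambda.\]
For small $c>0$, each end of $X^0$ is therefore symplectomorphic to
\[\big(T^2\times\{y\in Q:y_1y_2<c\}\big)/\Phi^2,\]
which is a neighborhood of $N_B$ in $\widehat V_B$ with $N_B$ removed. Adding a copy of $N_B$ at each end gives a closed symplectic manifold $X$ in which $X^0$ is dense.

The manifold $X$ is a union of a compact core of $X^0$ and two copies of $V_B$. These pieces are aspherical, and they are glued along aspherical 3-manifolds that are $\pi_1$-injective on both sides. Hence $X$ is aspherical. By Lemma \ref{Vlem}, $\chi(X)=4$ and $b_1(X)=0$, so $b_2(X)=2$. Since $X$ is almost complex and $b_1(X)=0$, the number $b_2^+(X)$ is odd. The intersection form is therefore unimodular and indefinite of rank two. Over $\QQ$, it is the form of $S^2\times S^2$.

Finally, consider the double cover of $X$ that is dual to the two copies of $N_B$. It consists of two copies of the core of $X^0$, glued along both of their boundary components. Since $b_1(X^0)=0$, the Mayer--Vietoris sequence shows that this cover has $b_1=1$. Every finite cover of a compact K\"ahler manifold has even first Betti number, so $X$ is not homotopy equivalent to one.
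\end{proof}

\end{document}
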